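# A Parallel Trust Region Method for Non-smooth Non-convex Minimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to logarithmic factors, how many rounds of parallel queries are needed to find a $(\delta,\epsilon)$-Goldstein stationary point of a Lipschitz function on $\mathbb R^d$. The answer is $\min\{d^{1/3},\epsilon^{-2}\}/(\delta\epsilon)$. For the upper bound, we propose a parallel trust region (PTR) method that plans a straight path and corrects it by steps of controlled length. PTR makes $O(\delta^{-1}\epsilon^{-3})$ stochastic gradient queries in total, as many as the optimal sequential method. The lower bound holds for all randomized algorithms with polynomially many queries per round, from polylogarithmic dimension upward. It also shows that gradient descent is nearly optimal for smooth non-convex problems in dimension $O(\log^2(1/\epsilon))$.

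## 1 Introduction

We study the problem
$$\min_{x\in\mathbb R^d} f(x),\tag{1}$$
where $f$ is $G$-Lipschitz and need not be convex or smooth. Such a function may have no small gradient at all. Following Goldstein (1977) and Zhang et al. (2020), we therefore look for a $(\delta,\epsilon)$-stationary point:
$$\operatorname{dist}\big(0,\partial_\delta f(x)\big)\le\epsilon,\qquad \partial_\delta f(x):=\operatorname{conv}\bigcup_{\|y-x\|\le\delta}\partial f(y).\tag{2}$$
Here $\partial f$ is the Clarke subdifferential. In this section, $G$ and the initial gap are treated as constants.

The sequential complexity of (2) is known. Cutkosky et al. (2023) use $O(\delta^{-1}\epsilon^{-3})$ stochastic gradients, and Kornowski (2026) proves a matching lower bound. When many gradients can be evaluated at once, the relevant cost is instead the number of adaptive rounds. Nemirovski (1994) asked how far parallelism reduces this cost for non-smooth convex problems. To our knowledge, the non-convex version of the question has remained open.

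**Contributions.** We settle the question up to logarithmic factors. Our starting point is the stochastic trust region method of Shen et al. (2019) for smooth finite sums. Its key idea is to control the step length explicitly, so that estimators corrected from an anchor point stay accurate for a predictable time. We apply this control to the *deviation from a planned path*. One batch of queries then supports a move much longer than the trust region radius. This gives the following results.

1. PTR$_1$ uses $O(\min\{d^{1/3},\epsilon^{-2}\}/(\delta\epsilon))$ rounds and $O(\delta^{-1}\epsilon^{-3})$ stochastic gradients when $d\ge\log(1/\epsilon)$.
2. PTR$_2$ uses the same number of rounds and $O(d\delta^{-1}\epsilon^{-3})$ stochastic function values.
3. No algorithm with polynomially many queries per round saves more than a logarithmic factor in rounds, once $d$ exceeds a polylogarithmic threshold.
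4. For functions with Lipschitz $p$-th derivative, $\tilde\Omega(\epsilon^{-(p+1)/p})$ rounds are needed to find a small gradient, already in dimension $O(\log^2(1/\epsilon))$.

### 1.1 Related Work

Lin et al. (2022) and Chen et al. (2023) reach (2) by running smooth methods on a randomized smoothing of $f$, whose gradient is $O(\sqrt d/\delta)$-Lipschitz. Kornowski and Shamir (2024) reduce the number of function evaluations to $O(d\delta^{-1}\epsilon^{-3})$. Faster smooth methods can also be run on the smoothing with large batches. Table 1 lists the resulting round counts. Our count is smaller than each of them when $d\ll\epsilon^{-6}$. For larger $d$, the sequential method is nearly optimal.

For convex problems, parallel speedups are due to Duchi et al. (2012) and Bubeck et al. (2019). Carmon et al. (2023) introduce the reweighted gradient estimator that we use in Section 4. Choosing steps by online learning is the idea of Cutkosky et al. (2023). We use it on two time scales.

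For smooth problems, the lower bound of Carmon et al. (2020) and its parallel version by Zhou et al. (2025) use dimension polynomial in $1/\epsilon$. Bubeck and Mikulincer (2020) beat gradient descent in fixed dimension. Chewi and Wibisono (2026) describe the low-dimensional complexity as unresolved.

| Method | Rounds |
|---|---|
| Sequential (Cutkosky et al., 2023) | $\delta^{-1}\epsilon^{-3}$ |
| Gradient descent on the smoothing | $d^{1/2}\delta^{-1}\epsilon^{-2}$ |
| Trust region (Shen et al., 2019) on the smoothing | $d^{1/2}\delta^{-1}\epsilon^{-3/2}$ |
| Optimistic method (Cutkosky et al., 2023) on the smoothing | $d^{1/4}\delta^{-1}\epsilon^{-3/2}$ |
| **PTR$_1$, PTR$_2$, and our lower bound** | $\min\{d^{1/3},\epsilon^{-2}\}\,\delta^{-1}\epsilon^{-1}$ |

*Table 1. Round complexities up to logarithms. Rows 2–4 treat batch estimates of the smoothed derivatives as exact.*

## 2 Preliminary

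**Notation.** The norm $\|\cdot\|$ is Euclidean, and $\Pi_r$ is the projection onto the centered ball of radius $r$. The letters $c$ and $C$ denote positive absolute constants.

**Assumption 2.1.** The function $f$ is $G$-Lipschitz, and $f(0)-\inf f\le\Delta$.

**Assumption 2.2.** The tolerances satisfy $\epsilon\le G$ and $\delta\le\Delta/G$.

We write $S=\Delta/(\delta\epsilon)$, so that $S\ge G/\epsilon\ge1$. In one *round*, an algorithm submits a batch of queries that may depend on all earlier answers.

### 2.1 Trust Region Steps

The first-order trust region subproblem is
$$\min_{\|h\|\le r}\langle g,h\rangle=-r\|g\|.\tag{3}$$
Its dual variable is $\lambda=\|g\|/r$. When $g$ is a sum whose terms arrive one at a time, (3) can be solved approximately by online gradient descent.

**Lemma 2.1** (Zinkevich, 2003). *Let $a_1=0$ and $a_{t+1}=\Pi_r(a_t-\eta g_t)$. For every sequence $g_1,\dots,g_n$,*
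$$\sum_t\langle g_t,a_t\rangle\le-r\Big\|\sum_tg_t\Big\|+\frac{r^2}{2\eta}+\frac\eta2\sum_t\|g_t\|^2 .$$

## 3 Methodology

We first give a meta algorithm for a continuously differentiable function $\phi$, which will later be a smoothing of $f$. It accesses $\phi$ through a *$(\rho,\sigma)$-estimator*. Given an anchor $y$, the estimator makes non-adaptive random queries and returns a random map $\hat g$. For every fixed $h$ with $\|h\|\le\rho$, this map satisfies
$$\mathbb E\,\hat g(h)=\nabla\phi(y+h),\qquad \mathbb E\|\hat g(h)\|^2\le\sigma^2.\tag{4}$$

Suppose that $\phi(0)-\inf\phi\le\Delta_\phi$. Set
$$K=\max\Big\{64,\Big\lceil\min\big\{(2\delta/\rho)^{2/3},(2000\sigma/\epsilon)^2\big\}\Big\rceil\Big\},\qquad n=\Big\lceil\frac{(2000\sigma/\epsilon)^2}{K}\Big\rceil,$$
$$N=\Big\lceil\frac{128\Delta_\phi}{\delta\epsilon}\Big\rceil,\qquad \ell=\frac{\delta}{4K},\qquad r=\frac{8\ell}{\sqrt K},\qquad M=\frac{\epsilon\ell}{r}.$$

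> **MetaAlgorithm 1: Parallel Trust Region Method**
>
> Start at $x=0$ and run $N$ phases. Each phase sets $D=0$ and repeats the following round $K$ times.
>
> 1. **Query.** For $t=1,\dots,n$, draw independent $s_t,s_t'$ uniformly from $[0,1]$. In one batch, obtain independent maps $\hat g_t$ and $\hat g_t'$ at the anchors $x+(t-1+s_t)D/n$ and $x+(t-1+s_t')D/n$.
> 2. **Correct.** Set $h_0=a_1=0$. For $t=1,\dots,n$, compute
> $$g_t=\hat g_t(h_{t-1}+s_ta_t),\qquad g_t'=\hat g_t'(h_{t-1}+s_t'a_t),$$
> $$h_t=h_{t-1}+a_t,\qquad a_{t+1}=\Pi_{r/n}\Big(a_t-\frac{r}{\sigma n^{3/2}}\,g_t\Big).$$
> 3. **Accept.** Let $\bar g=\frac1n\sum_tg_t$ and $\theta=\min\{1,M/\|\bar g\|\}$. With probability $\theta$, replace $x$ by $x+D+h_n$.
> 4. **Plan.** Let $\bar g'=\frac1n\sum_tg_t'$. Replace $D$ by $\Pi_\ell\big(D-\frac{r}{2M}\theta\bar g'\big)$.
>
> Output the starting point $\hat x$ of a uniformly random phase.

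**Theorem 3.1.** *Given a $(\rho,\sigma)$-estimator, MetaAlgorithm 1 uses $NK$ rounds and $2nNK$ estimator calls. With probability at least $3/4$, the set $\operatorname{conv}\{\nabla\phi(y):\|y-\hat x\|\le\delta/2\}$ contains a vector of norm at most $\epsilon/2$.*

*Proof.* The counts are immediate. Every argument passed to an estimator has norm at most $r=2\delta K^{-3/2}$. By the choice of $K$, either $r\le\rho$, or $n=1$ and every argument is zero. Hence (4) always applies. Put $\varsigma=\sigma/\sqrt n\le\epsilon\sqrt K/2000$.

**One round.** Condition on $x$ and $D$. Define
$$u_t=x+\frac tnD+h_t,\qquad \nabla_t=\int_0^1\nabla\phi\big(u_{t-1}+s(u_t-u_{t-1})\big)\,ds,\qquad \bar\nabla=\frac1n\sum_t\nabla_t .$$
The segment $[u_{t-1},u_t]$ depends only on the unprimed samples with index below $t$. Therefore the vectors $g_t-\nabla_t$ are martingale differences. Given all unprimed samples, $\theta$ is fixed and the $g_t'$ are independent with means $\nabla_t$. It follows that
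$$\mathbb E\|\bar g'-\bar\nabla\|^2\le\varsigma^2,\qquad \mathbb E\|\bar g'-\bar g\|^2\le2\varsigma^2,\qquad \mathbb E\big[\theta(\bar g'-\bar\nabla)\big]=0.\tag{5}$$

The fundamental theorem of calculus and Lemma 2.1 give
$$\phi(u_n)-\phi(x)=\langle\bar\nabla,D\rangle+\sum_t\langle\nabla_t,a_t\rangle\le\langle\bar\nabla,D\rangle-r\|\bar g\|+Z,$$
where
$$Z=\frac{r\sigma}{2\sqrt n}+\frac{r}{2\sigma n^{3/2}}\sum_t\|g_t\|^2+\Big|\sum_t\langle\nabla_t-g_t,a_t\rangle\Big|.$$
The last sum has second moment at most $n\sigma^2(r/n)^2$. Thus $\mathbb EZ\le2r\varsigma$.

Write $b=\theta\bar g'$ and $q=\theta\|\bar g\|=\min\{\|\bar g\|,M\}$, and let $x^+$ be the next iterate. Since $Z\ge0$ and $\theta\le1$, (5) yields
$$\mathbb E[\phi(x^+)-\phi(x)]\le\mathbb E[\langle b,D\rangle-rq]+2r\varsigma.\tag{6}$$
Moreover, $\|b\|^2\le2q^2+2\|\bar g'-\bar g\|^2$, so
$$\mathbb E\|b\|^2\le2M\,\mathbb Eq+4\varsigma^2.\tag{7}$$

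**One phase.** Index the rounds of a phase by $k$. Lemma 2.1 and (7) give
$$\mathbb E\sum_k\langle b_k,D_k\rangle\le-\ell\,\mathbb E\Big\|\sum_kb_k\Big\|+\frac{\ell^2M}{r}+\frac r2\,\mathbb E\sum_kq_k+\frac{Kr\varsigma^2}{M}.$$
By (5), the vectors $b_k-\theta_k\bar\nabla_k$ are martingale differences, and their sum has expected norm at most $\sqrt K\varsigma$. Define
$$V=\ell\,\Big\|\sum_k\theta_k\bar\nabla_k\Big\|+\frac r2\sum_kq_k .$$
Summing (6) over the phase, we obtain
$$\mathbb EV\le\mathbb E[\phi(x_{\rm start})-\phi(x_{\rm end})]+\frac{\ell^2M}{r}+\ell\sqrt K\varsigma+2Kr\varsigma+\frac{Kr\varsigma^2}{M}.$$
Let $U=\delta\epsilon/4=\ell K\epsilon=rKM$. The term $\ell^2M/r$ equals $U/64$. The last three terms add up to at most $(17/2000+64/2000^2)U\le U/64$. The decreases of $\phi$ telescope over the phases, and $\Delta_\phi/N\le U/32$. So $\mathbb EV\le U/16$ for a uniformly random phase. By Markov's inequality, $V<U/4$ with probability at least $3/4$.

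**The certificate.** Suppose that $V<U/4$. A round with $\theta_k<1$ has $q_k=M$, so there are fewer than $K/2$ such rounds. Hence $\sum_k\theta_k\ge K/2$, and
$$\Big\|\frac{\sum_k\theta_k\bar\nabla_k}{\sum_k\theta_k}\Big\|\le\frac{U/(4\ell)}{K/2}=\frac\epsilon2 .$$
This vector is an average of gradients of $\phi$. All of them are taken within distance $K(\ell+r)\le\delta/2$ of the start of the phase. ∎

**Remark 3.1.** The acceptance probability compares the dual variable $\|\bar g\|/r$ of (3) with the threshold $M/r$. A large dual variable contributes the fixed decrease $rM$ to (6). A small one contributes a short vector to the certificate. This is the counterpart of the dual-variable test of Shen et al. (2019). It also resembles the momentum damping of Carmon et al. (2022).

**Remark 3.2.** A method that moves only $\rho$ per round needs $\delta/\rho$ rounds to travel distance $\delta$. Here only the correction must be shorter than $\rho$. The planned move may be longer than the correction by a factor of order $\sqrt K$, which gives $K\approx(\delta/\rho)^{2/3}$.

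## 4 Parallel Trust Region Method: Type I

We apply MetaAlgorithm 1 to
$$\phi(x)=\mathbb Ef(x+\rho\xi),\qquad \xi\sim\mathcal N(0,I),\qquad \rho=\frac{\delta/2}{\sqrt d+\sqrt{2\log(4G/\epsilon)}}.$$
In this section, a query at a point $x$ of differentiability returns a random vector $\mathsf G(x)$. It has mean $\nabla f(x)$ and satisfies $\mathbb E\|\mathsf G(x)\|^2\le G^2$.

### 4.1 Gradient Estimator: Case (1)

PTR$_1$ uses the estimator of Carmon et al. (2023):
$$\hat g(h)=W_h(\xi)\,\mathsf G(y+\rho\xi),\qquad W_h(\xi)=\exp\Big(\frac{\langle h,\xi\rangle}{\rho}-\frac{\|h\|^2}{2\rho^2}\Big).\tag{8}$$
The term of (8) that is linear in $h$ has mean $\nabla^2\phi(y)h$. It plays the role of the Hessian correction in Shen et al. (2019).

**Lemma 4.1.** *The estimator (8) satisfies (4) with $\sigma^2=eG^2$.*

*Proof.* The weight $W_h$ is the density of $\mathcal N(h/\rho,I)$ relative to $\mathcal N(0,I)$, which gives the mean. For the second moment, $\mathbb EW_h^2=\exp(\|h\|^2/\rho^2)\le e$. ∎

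**Corollary 4.1.** *Under Assumptions 2.1 and 2.2, PTR$_1$ returns a $(\delta,\epsilon)$-stationary point with probability at least $3/4$. It uses*
$$O\Big(\frac{\Delta}{\delta\epsilon}\min\Big\{\big(d+\log(G/\epsilon)\big)^{1/3},\ \frac{G^2}{\epsilon^2}\Big\}\Big)\tag{9}$$
*rounds and $O(\Delta G^2/(\delta\epsilon^3))$ stochastic gradients.*

*Proof.* We have $\inf\phi\ge\inf f$ and $\phi(0)\le f(0)+G\delta/2$, so we may take $\Delta_\phi=2\Delta$. Then $N=O(S)$ and $nK=O(G^2/\epsilon^2)$, which gives both counts.

By Gaussian concentration, $\Pr(\|\rho\xi\|>\delta/2)\le\epsilon/(4G)$. Let $\|y-\hat x\|\le\delta/2$. The conditional mean of $\nabla f(y+\rho\xi)$ given $\|\rho\xi\|\le\delta/2$ lies in the compact convex set $\partial_\delta f(\hat x)$. It differs from $\nabla\phi(y)$ by at most $2G\cdot\epsilon/(4G)=\epsilon/2$. Hence the vector in Theorem 3.1 is within $\epsilon/2$ of $\partial_\delta f(\hat x)$. ∎

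## 5 Parallel Trust Region Method: Type II

We now suppose that only function values are available. Let $f=\mathbb E_\omega f(\cdot\,;\omega)$, where each $f(\cdot\,;\omega)$ is $G$-Lipschitz and one sample $\omega$ can be evaluated at two points.

### 5.1 Gradient Estimator: Case (2)

PTR$_2$ keeps $\phi$ and $\rho$. Its estimator is the average of $d$ independent copies of
$$W_h(\xi)\,\frac{f(y+\rho\xi;\omega)-f(y+\rho\xi';\omega)}{\rho}\Big(\xi-\frac h\rho\Big),\tag{10}$$
where $\xi$ and $\xi'$ are independent standard Gaussians.

**Lemma 5.1.** *This estimator satisfies (4) with $\sigma=CG$.*

The proof is in Appendix A.1. Repeating the proof of Corollary 4.1 gives the following.

**Corollary 5.1.** *Under Assumptions 2.1 and 2.2, PTR$_2$ returns a $(\delta,\epsilon)$-stationary point with probability at least $3/4$. It uses the number of rounds in (9) and $O(d\Delta G^2/(\delta\epsilon^3))$ function values.*

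## 6 Lower Bound

We allow any randomized algorithm that makes at most $Q$ queries per round, at arbitrary points. The oracle may be any *local* oracle: its answer depends only on $f$ in an arbitrarily small neighborhood of the query. Exact values and gradients are included.

**Theorem 6.1.** *Let Assumption 2.2 hold, and put $\Gamma=\log(SQ)$. Suppose that $S\ge C$, $d\ge C\Gamma^2$ and $G/\epsilon\ge C\Gamma^2$. Consider an algorithm that finds a $(\delta,\epsilon)$-stationary point with probability above $1/4$ for every $f$ satisfying Assumption 2.1. Its number of rounds is at least*
$$\frac{c}{\Gamma^6}\cdot\frac{\Delta}{\delta\epsilon}\min\Big\{d^{1/3},\frac{G^2}{\epsilon^2}\Big\}.$$

The construction has two parts. A *lock* takes $K$ rounds to open in dimension about $K^3$. A binary tree of height $J$ then puts about $2^J$ locks in sequence, using only $J+1$ blocks of coordinates. In this section, $K\ge1$ and $J\ge2$ are free integers. We write $\operatorname{cl}(t;a,b)=\min\{\max\{t,a\},b\}$, and $F'(y;w)$ denotes the one-sided derivative of $F$ at $y$ along $w$.

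### 6.1 A Lock

Fix orthonormal *keys* $v_1,\dots,v_{K+1}\in\mathbb R^m$. Write $x_j=\langle v_j,x\rangle$ and $\tau=K^{-3/2}/160$. Define
$$\mu_1=\sqrt Kx_1,\qquad \mu_j=\operatorname{cl}\Big(\mu_{j-1};\sqrt Kx_j-\frac jK,\sqrt Kx_j+\frac jK\Big)\quad(2\le j\le K),$$
$$\mu=\operatorname{cl}(\mu_K;x_{K+1}-2,x_{K+1}+2),$$
$$\nu_t(x)=\min_{\alpha\in[-100,100]^t}\Big\{\Big(1+\Big\|x-\sum_{j\le t}\alpha_jv_j\Big\|^2\Big)^{1/2}+\tau\|\alpha\|_1\Big\},\qquad \nu=\nu_K.$$
The lock and its truncations are
$$z=\max\{0,\min\{89+\mu,159-2\nu\}\},\qquad z^{(t)}=\max\{0,\min\{89+\mu_{t+1},159-2\nu_t\}\}.$$
For $0\le t<K$, the function $z^{(t)}$ involves only $v_1,\dots,v_{t+1}$. The staggered offsets follow Nemirovski (1994), and $\nu$ serves the purpose of the wall function of Bubeck et al. (2019).

**Lemma 6.1.** *The lock is $2\sqrt K$-Lipschitz, and its values on any ball of radius $1$ differ by at most $6$. For each $x$, there is a vector $w$ such that one of the following holds on the whole unit ball around $x$:*

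*(i) $\|w\|\le100$, and $z'(y;w)\ge1$ whenever $z(y)\le100$.*

*(ii) $\|w\|=1$, $z'(y;w)\ge0$, and the norm has derivative at most $-1/2$ at $y$ along $w$.*

**Lemma 6.2.** *Let $0\le t<K$, and let $P_t$ project onto the orthogonal complement of $v_1,\dots,v_t$. Suppose that*
$$|x_j|\le\tfrac\tau2\|P_tx\|\quad\text{for all }j>t.\tag{11}$$
*Then $z(y)=z^{(t)}(y)\le91$ whenever $\|y-x\|\le\tau/4$.*

The proofs are in Appendices A.2 and A.3.

### 6.2 A Tree of Locks

Split $x$ into blocks $x^{(0)},\dots,x^{(J)}\in\mathbb R^m$. Any remaining coordinates are ignored. Set
$$\Lambda=2200J,\qquad E_k=2^k\Lambda,\qquad s_0=\Lambda/100,\qquad s_k=2^{k-1}\ \ (k\ge1).$$
Take a complete binary tree of height $J$. Each node $a$ of height $k$ has its own lock $z_a$, and we put $\zeta_a(x)=z_a(x^{(k)}/s_k)$.

For a leaf, let $\pi_a=s_0\zeta_a$. For a node of height $k\ge1$ with left child $a0$ and right child $a1$, abbreviate $E=E_{k-1}$, $s=s_k=E/\Lambda$ and $\zeta=\zeta_a$. Define
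$$\pi_a=\begin{cases}\operatorname{cl}\big(\pi_{a0};\,E-7s-E(92-\zeta),\,E-s(99-\zeta)\big),&\zeta\le92,\\ E-s(99-\zeta),&92\le\zeta\le99,\\ E+\min\{\pi_{a1},E(\zeta-99)\},&\zeta\ge99.\end{cases}\tag{12}$$
By induction, $\pi_a\ge0$ and the branches agree where they meet. The right side is nondecreasing in $\zeta$, $\pi_{a0}$ and $\pi_{a1}$. The hard function is
$$f(x)=-\min\{\pi_{\rm root}(x),E_J\}+\kappa\sum_{k=0}^J\|x^{(k)}\|,\qquad\kappa=\frac1{200(J+1)}.$$

The function $\pi_{\rm root}$ is a continuous selection of finitely many pieces. Each piece is a constant plus $s_k\zeta_a$ or $\Lambda s_k\zeta_a$. Hence
$$f\text{ is }(2\Lambda\sqrt K+1)\text{-Lipschitz},\qquad f(0)-\inf f\le E_J.\tag{13}$$

**Lemma 6.3.** *If $\zeta_{\rm root}(x)\le91$, then $\operatorname{dist}(0,\partial_{1/2}f(x))\ge\kappa/2$.*

*Proof.* Let $B$ be the open unit ball around $x$. Since $s_k\ge1$, each $\zeta_a$ varies by at most $6$ on $B$. In particular, $\zeta_{\rm root}<99$ and $\pi_{\rm root}<E_J$ on $B$. For the same reason, no node uses both outer branches of (12) on $B$. So on $B$, the function $\pi_{\rm root}$ involves only the locks of one root-to-leaf path. Apply Lemma 6.1 to the lock of height $k$ on this path, at the point $x^{(k)}/s_k$, to obtain $w_k$.

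Suppose that some $w_k$ is of type (ii). Let $w$ equal $w_k$ in block $k$ and zero elsewhere. Monotonicity of (12) gives $f'(y;w)\le-\kappa/2$ on $B$.

Otherwise let $w=(w_0,\dots,w_J)$. We claim that for each path node $a$ of height $k$ and each $y\in B$,
$$\pi_a(y)\le E_k\quad\Longrightarrow\quad\pi_a'(y;w)\ge1.$$
For the leaf, this is (i), because $E_0=100s_0$. For an internal node, the derivative is that of a piece of (12) that is selected arbitrarily close to $y$. There are two possibilities.

- The piece is affine in $\zeta$ with slope at least $s$. Then $\pi_a(y)\le2E$ forces $\zeta(y)\le100$, and (i) applies.
- The piece is $\pi_{a0}$ or $E+\pi_{a1}$. Then that child lies on the path and has value at most $E$, and the induction hypothesis applies.

This proves the claim. Consequently $f'(y;w)\le-1+100\kappa(J+1)=-1/2$ on $B$, while $\|w\|\le100\sqrt{J+1}$.

In both cases, every gradient of $f$ on $B$ satisfies $\langle\nabla f(y),w\rangle\le-\kappa\|w\|/2$. This inequality passes to limits and convex combinations, and hence to $\partial_{1/2}f(x)$. ∎

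**Lemma 6.4.** *Draw the keys of each node uniformly at random, independently across nodes, with $m\ge CK^3\log(2^JKQ)$. Let an algorithm use fewer than $R=2^{J-2}K$ rounds. With probability at least $3/4$, its output satisfies $\zeta_{\rm root}\le91$. This holds even if a query at $x$ reveals $f$ on the ball of radius $\tau/4$ around $x$.*

*Proof.* Order the nodes so that each comes after its left subtree and before its right subtree. Number the leaves of the left half of the tree by $b=0,\dots,2^{J-1}-1$.

**Critical leaves.** Call $b$ *critical* if
$$(b\bmod2^k)+0.91\le(1-99/\Lambda)2^k\quad\text{for all }0\le k<J.\tag{14}$$
If (14) fails at $k$, the positive integer $i=2^k-(b\bmod2^k)$ satisfies $0.09i\le i-0.91<99\cdot2^k/\Lambda$. This excludes at most a fraction $1100/\Lambda=1/(2J)$ of the leaves. So at least $2^{J-2}$ leaves are critical.

Fix a critical $b$. Suppose that $\zeta_a(y)\le91$ for $a=b$ and for every later node $a$. We show by induction that the ancestor $a$ of $b$ at height $k$ satisfies
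$$\pi_a(y)\le\big((b\bmod2^k)+0.91\big)E_0,$$
and that $\pi_a(y)$ is given by a fixed formula in the locks up to $b$. Both statements hold for $a=b$. For a proper ancestor there are two cases.

- If $b$ is in the left subtree, then $\zeta_a(y)\le91$. The lower limit in (12) is negative, and the upper limit is at least $(1-99/\Lambda)E$. By (14), $\pi_a(y)=\pi_{a0}(y)$.
- If $b$ is in the right subtree, then $a$ and its left subtree precede $b$, and $\pi_a(y)\le E+\pi_{a1}(y)$.

This completes the induction.

**Simulation.** List the first $R$ pairs $(b,t)$, with $b$ critical and $0\le t<K$, in lexicographic order. For the $i$-th pair, let $\mathcal K_i$ consist of all keys of nodes before $b$ and the first $t$ keys of $b$. Let $f_i$ be the formula for $f$ just obtained, with $z_b$ replaced by $z_b^{(t)}$. For $i<R$, it depends only on $\mathcal K_{i+1}$.

Fix the algorithm's random seed, and answer round $i$ using $f_i$. Treat the output as a query in round $R$. The queries of round $i$ are then determined by $\mathcal K_i$.

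Given $\mathcal K_i$, each remaining key of $b$ is uniform on the unit sphere in the range of $P_t$. Each key of a later node is uniform on the sphere of its block. By the spherical cap bound, one query and one such key violate (11) with probability at most $2\exp(-(m-K)\tau^2/8)$. Here we use $t=0$ for later nodes, and note that (11) is invariant under scaling.

There are at most $RQ$ queries and $2^{J+1}(K+1)$ keys. By the choice of $m$, no violation occurs with probability at least $3/4$. On this event, Lemma 6.2 and the induction above give $f=f_i$ within distance $\tau/4$ of every query of round $i$. The simulated and true runs therefore coincide. The root comes after every critical leaf, so $\zeta_{\rm root}\le91$ at the output. ∎

*Proof of Theorem 6.1.* By Lemmas 6.3 and 6.4, an algorithm with fewer than $2^{J-2}K$ rounds finds a $(1/2,\kappa/4)$-stationary point of $f$ with probability at most $1/4$. Replace $f$ by
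$$x\mapsto\frac{8\delta\epsilon}{\kappa}\,f\Big(\frac{x}{2\delta}\Big).$$
The tolerances become $(\delta,\epsilon)$. By (13), the Lipschitz constant is $O(\epsilon J^2\sqrt K)$ and the gap is $O(\delta\epsilon J^22^J)$.

Choose the largest $J$ for which this bound on the gap is at most $\Delta$. Then $J=O(\Gamma)$ and $2^J=\Omega(S/\Gamma^2)$. Take
$$K=\Big\lfloor c\min\Big\{\Big(\frac d{\Gamma^2}\Big)^{1/3},\frac{G^2}{\epsilon^2\Gamma^4}\Big\}\Big\rfloor .$$
Since $K\le S^2$, we have $\log(2^JKQ)=O(\Gamma)$. For small $c$, the blocks fit in $\mathbb R^d$ and the Lipschitz constant is at most $G$. For large $C$, the hypotheses give $K\ge1$ and $J\ge2$. Averaging over the keys gives a fixed hard function. ∎

### 6.3 Smooth Functions in Low Dimension

**Corollary 6.1.** *Fix an integer $p\ge1$. Put $T=\Delta L^{1/p}\epsilon^{-(p+1)/p}$ and $\Gamma=\log(2+TQ)$. Suppose that $T\ge C_p\Gamma^6$ and $d\ge C\Gamma^2$. Consider functions on $\mathbb R^d$ with gap at most $\Delta$ and $L$-Lipschitz $p$-th derivative. Finding a point with gradient norm at most $\epsilon$, with probability above $1/4$, requires $c_pT/\Gamma^6$ rounds of $Q$ local queries. The constants $c_p$ and $C_p$ depend only on $p$.*

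The proof is in Appendix A.4. For $p=1$, the corollary rules out any algorithm with $\operatorname{poly}(d)\,\epsilon^{-2+\gamma}$ queries, for every fixed $\gamma>0$. For $p=2$, it shows that the $\epsilon^{-3/2}$ iteration count of Shen et al. (2019) is nearly optimal in polylogarithmic dimension.

## Conclusion

Controlling the deviation from a planned path gives a parallel method for non-smooth non-convex minimization with the query count of the optimal sequential method. Its round complexity matches our lower bound up to logarithmic factors. The results count oracle rounds: the computation between rounds is sequential and costs $O(d)$ operations per query. We leave open the exact logarithmic factors, dimensions below the threshold in Theorem 6.1, and the regime $\delta>\Delta/G$.

## References

- S. Bubeck, Q. Jiang, Y. T. Lee, Y. Li, A. Sidford. Complexity of highly parallel non-smooth convex optimization. NeurIPS, 2019.
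- S. Bubeck, D. Mikulincer. How to trap a gradient flow. COLT, 2020.
- Y. Carmon, J. Duchi, O. Hinder, A. Sidford. Lower bounds for finding stationary points I. Mathematical Programming, 2020.
- Y. Carmon, D. Hausler, A. Jambulapati, Y. Jin, A. Sidford. Optimal and adaptive Monteiro–Svaiter acceleration. NeurIPS, 2022.
- Y. Carmon, A. Jambulapati, Y. Jin, Y. T. Lee, D. Liu, A. Sidford, K. Tian. ReSQueing parallel and private stochastic convex optimization. FOCS, 2023.
- L. Chen, J. Xu, L. Luo. Faster gradient-free algorithms for nonsmooth nonconvex stochastic optimization. ICML, 2023.
- S. Chewi, A. Wibisono. Complexity of non-log-concave sampling in Fisher information. arXiv:2605.15859, 2026.
- A. Cutkosky, H. Mehta, F. Orabona. Optimal stochastic non-smooth non-convex optimization through online-to-non-convex conversion. ICML, 2023.
- J. Duchi, P. Bartlett, M. Wainwright. Randomized smoothing for stochastic optimization. SIAM Journal on Optimization, 2012.
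- A. Goldstein. Optimization of Lipschitz continuous functions. Mathematical Programming, 1977.
- G. Kornowski. The complexity of finding stationary points in nonsmooth nonconvex optimization. arXiv:2609.17780, 2026.
- G. Kornowski, O. Shamir. An algorithm with optimal dimension-dependence for zero-order nonsmooth nonconvex stochastic optimization. JMLR, 2024.
- T. Lin, Z. Zheng, M. Jordan. Gradient-free methods for deterministic and stochastic nonsmooth nonconvex optimization. NeurIPS, 2022.
- A. Nemirovski. On parallel complexity of nonsmooth convex optimization. Journal of Complexity, 1994.
- Z. Shen, P. Zhou, C. Fang, A. Ribeiro. A stochastic trust region method for non-convex minimization. arXiv:1903.01540, 2019.
- J. Zhang, H. Lin, S. Jegelka, S. Sra, A. Jadbabaie. Complexity of finding stationary points of nonconvex nonsmooth functions. ICML, 2020.
- H. Zhou, A. Han, A. Takeda, M. Sugiyama. The adaptive complexity of finding a stationary point. COLT, 2025.
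- M. Zinkevich. Online convex programming and generalized infinitesimal gradient ascent. ICML, 2003.

## A Appendix

### A.1 Proof of Lemma 5.1

After the shift $\xi\mapsto\xi+h/\rho$, the mean of (10) is
$$\rho^{-1}\mathbb E\big[(f(y+h+\rho\xi)-f(y+\rho\xi'))\,\xi\big]=\nabla\phi(y+h).$$
The function $W_h^2$ is $\exp(\|h\|^2/\rho^2)$ times the relative density of $\mathcal N(2h/\rho,I)$. So the second moment of (10) is at most $e\,\mathbb E[Y^2\|\xi+h/\rho\|^2]$, where
$$Y=\rho^{-1}\big(f(y+2h+\rho\xi;\omega)-f(y+\rho\xi';\omega)\big).$$
For fixed $\omega$, $Y$ is a $\sqrt2G$-Lipschitz function of $(\xi,\xi')$ with $|\mathbb EY|\le2G$. Gaussian concentration gives $\mathbb EY^4=O(G^4)$. Also $\mathbb E\|\xi+h/\rho\|^4=O(d^2)$. By Cauchy–Schwarz, (10) has second moment $O(dG^2)$. Its mean has norm at most $G$, so the average of $d$ copies has second moment $O(G^2)$. ∎

### A.2 Proof of Lemma 6.1

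Let $\mathcal B=\{\sum_{j\le K}\alpha_jv_j:|\alpha_j|\le100\}$. The function $\nu$ is convex and $1$-Lipschitz. Since $100K\tau\le1$,
$$|x_{K+1}|\le\operatorname{dist}(x,\mathcal B)\le\nu(x)\le\operatorname{dist}(x,\mathcal B)+2,\qquad\nu(x)\le1+\|x\|.$$
The function $\mu$ is $\sqrt K$-Lipschitz and satisfies $|\mu-x_{K+1}|\le2$. These facts give the first two claims, as well as $\mu\ge-\nu-2$. Below, $y$ ranges over the unit ball around $x$.

**Case $\nu(x)>74$.** Here $\nu(y)>73$, so $159-2\nu(y)<89+\mu(y)$. Thus $z=\max\{0,159-2\nu\}$ near $y$. Take $w=-x/\|x\|$. Convexity gives
$$\nu'(y;-x)\le\nu(y-x)-\nu(y)<0,$$
so $z'(y;w)\ge0$. Similarly, the derivative of the norm along $w$ is at most $(\|y-x\|-\|y\|)/\|x\|$. This is at most $-1/2$ because $\|x\|>73$. Hence (ii) holds.

**Case $\nu(x)\le74$.** Let $\bar x$ be the projection of $x$ onto $\mathcal B$, and take
$$w=\bar x-x+15\Big(v_{K+1}+K^{-1/2}\sum_{j\le K}v_j\Big).$$
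Then $\|w\|\le74+15\sqrt2<100$ and $\nu(x+w)\le2+15\sqrt2<24$. Since $\nu(y)\le75$, we have $z(y)\ge9$.

Suppose that $z(y)\le100$. The lock is built from finitely many maxima and minima, so $z'(y;w)$ is the derivative of a piece whose value at $y$ is $z(y)$. The zero piece is excluded. Three kinds of pieces remain.

- *The piece $159-2\nu$.* Then $\nu(y)\ge29$, so $\nu'(y;w)\le\nu(y+w)-\nu(y)\le-4$. The derivative is at least $8$.
- *A piece $89+y_{K+1}\pm2$.* Then $x_{K+1}\le14$. The derivative is $15-x_{K+1}\ge1$.
- *A piece $89+\sqrt Ky_j+\beta$ with $j\le K$ and $|\beta|\le1$.* Then $|x_j|\le91$, so $\bar x_j=x_j$. The derivative is $15$.

Hence (i) holds. ∎

### A.3 Proof of Lemma 6.2

For $j>t$ and $\|y-x\|\le\tau/4$, condition (11) gives
$$|y_j|\le\tfrac\tau2\big(\|P_ty\|+1\big)\le\tau\sqrt{1+\|P_ty\|^2}.\tag{15}$$
Take a minimizer $\alpha$ in the definition of $\nu_t(y)$ and extend it by zeros. The residual $y-\sum_j\alpha_jv_j$ has norm at least $\|P_ty\|$. By (15), the square root term has partial derivative at most $\tau$ in absolute value in each $\alpha_j$ with $j>t$. So $\alpha$ satisfies the optimality conditions of the convex problem defining $\nu(y)$. Therefore
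$$\nu(y)=\nu_t(y)\ge\sqrt{1+\|P_ty\|^2}.$$

If $\nu(y)\ge80$, then $z(y)=z^{(t)}(y)=0$. Otherwise (15) gives $|y_j|<\frac12K^{-3/2}$ for all $j>t$, and hence
$$|\mu_{t+1}(y)|\le\frac{t+3/2}{K}\le\frac32 .$$
For $t+2\le j\le K$, the interval defining $\mu_j$ contains $[-(j-\frac12)/K,(j-\frac12)/K]$. The interval defining $\mu$ contains $[-\frac32,\frac32]$. None of these intervals changes the value, so $\mu(y)=\mu_{t+1}(y)$. Thus $z(y)=z^{(t)}(y)\le91$. ∎

### A.4 Proof of Corollary 6.1

Take $K=1$, so that $\tau$ is a constant and the hard function $f$ lives in dimension $d_0=O(J(J+\log Q))$. Let $F$ be the $p$-fold convolution of $f$ with the uniform distribution on the ball of radius $\varrho=\tau/(8p)$ in $\mathbb R^{d_0}$.

One such convolution turns a function bounded by $A$ into an $(Ad_0/\varrho)$-Lipschitz function. By (13), $\nabla^pF$ is therefore $L_0$-Lipschitz with $L_0=O_p(Jd_0^p)$. The gap of $F$ is at most $\Delta_0=E_J+1$.

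Near any $x$, the function $F$ is determined by $f$ within distance $\tau/4$ of $x$. Also $\nabla F(x)\in\partial_{1/2}f(x)$. By Lemmas 6.3 and 6.4, reaching gradient norm $\epsilon_0=\kappa/4$ with probability above $1/4$ takes at least $2^{J-2}$ rounds.

Rescale the argument and the value of $F$ so that $(\epsilon_0,L_0)$ becomes $(\epsilon,L)$. This preserves the quantity
$$T_0=\Delta_0L_0^{1/p}\epsilon_0^{-(p+1)/p}=O_p\big(2^JJ^5(J+\log Q)\big),$$
and the new gap is at most $\Delta$ whenever $T_0\le T$. Choose $J$ so that $2^J$ is a sufficiently small multiple of $T/\Gamma^6$, depending only on $p$. Then $T_0\le T$ and $d_0=O(\Gamma^2)$. The hypotheses ensure that $J\ge2$ and $d_0\le d$. ∎
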